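\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{m}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hm}{\mathcal H^{m}}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\title{The fractional Michael--Simon inequality without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that the fractional Michael--Simon inequality, known
for convex hypersurfaces, is false for general closed hypersurfaces of $\R^n$.
More precisely, for $0<q<n-1$ we study its geometric form
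$|\Sigma|^{1-q/(n-1)}\le C\int_\Sigma|H_s|^{q/s}$. Nested spheres that maximize
a penalized fractional perimeter violate it whenever $s<\frac{n-1}{n}$, and
corrugated spheres violate it whenever $q<s$. We then prove that both thresholds
are sharp: if $\frac{n-1}{n}<s\le q$, the geometric inequality holds for every
smooth closed embedded hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

The inequality of Michael and Simon \cite{MS} and Allard \cite{All} is a Sobolev
inequality on submanifolds in which the geometry enters only through the mean
curvature. A counterpart for the fractional mean curvature of Caffarelli,
Roquejoffre and Savin \cite{CRS} was proved by Cabr\'e, Cozzi and Csat\'o
\cite{CCC} on boundaries of convex sets. Thompson \cite{Tho} later obtained it on
hypersurfaces with zero fractional mean curvature, by means of a lower bound for
the area in balls; see \cite{KT} for density estimates with general kernels.
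Upper bounds for the area of nonlocal minimal surfaces are known under stability
\cite{CSV}, finite Morse index \cite{CFS}, or a bound on the fractional perimeter
\cite{WWW}. For general hypersurfaces, to our knowledge, the validity of the
inequality of \cite{CCC} has remained open, even for constant functions.

In the present paper we answer this question in the negative. Our starting point
is the work of Gambicchia, Novaga and Talluri \cite{GNT}, who maximize the
fractional perimeter among alternating concentric shells and obtain sets whose
curvature vanishes on all spheres but the outermost. Such a set has a large area
and little curvature. By adding a penalization, we spread the curvature over the
spheres in a prescribed way, and this gives a counterexample for
$s<\frac{n-1}n$. A second idea of \cite[Section 4.3]{GNT} is that closely packed
spheres carry a large stress, which is balanced up to bounded correctors. We
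extend this to hypersurfaces with no symmetry and use it to prove that the value
$\frac{n-1}n$ is sharp.

\subsection{Notation and main result}
Let $n\ge2$, $m:=n-1$ and $s\in(0,1)$. We call $E\subset\R^n$ \emph{admissible}
if it is nonempty, open and bounded, with smooth boundary $\Sigma=\partial E$. We
denote the outer normal by $\nu$ and set, for $x\in\Sigma$,
\begin{equation}\label{H}
 H_s(x):=\mathrm{p.v.}\!\int_{\R^n}\frac{\one_{E^c}(y)-\one_E(y)}{|x-y|^{n+s}}\,dy
 =\frac2s\int_\Sigma\frac{(y-x)\cdot\nu(y)}{|x-y|^{n+s}}\,d\Hm(y).
\end{equation}
Let $\sigma\in(0,1)$ and $p\ge1$, with $q:=\sigma p<m$. The fractional
Michael--Simon inequality is
\begin{equation}\label{MS}
 \|v\|^p_{L^{\frac{mp}{m-q}}(\Sigma)}\le C\Big(\int_\Sigma\int_\Sigma
 \frac{|v(x)-v(y)|^p}{|x-y|^{m+q}}+\int_\Sigma|H_s|^{q/s}|v|^p\Big),
 \qquad v\in W^{\sigma,p}(\Sigma),
\end{equation}
with $C$ independent of $E$ and $v$. By \cite{CCC}, it holds for convex $E$ and
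all values of the parameters. For $v\equiv1$ it becomes the geometric inequality
\begin{equation}\label{A}
 \Hm(\Sigma)^{1-q/m}\le C\int_\Sigma|H_s|^{q/s}\,d\Hm .
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
Let $0<q<m$.
\begin{enumerate}
\item[(i)] If $s<m/n$ or $q<s$, there is no constant for which \eqref{A} holds for
all admissible sets. Hence \eqref{MS} is false for all $\sigma,p$ with $\sigma p=q$.
\item[(ii)] If $m/n<s\le q$, then \eqref{A} holds for all admissible sets, with
$C=C(n,s,q)$.
\end{enumerate}
\end{theorem}

We deduce it from the next three theorems. From now on $c$ and $C$ are positive
constants that depend only on $n$ and $s$, unless stated otherwise.

\begin{theorem}\label{shells}
For every $M\ge2$ there is an admissible set bounded by $M$ concentric spheres,
with radii $r_1>\dots>r_M$, such that
\[
 |H_s|\le j^{s-1}\ \text{ on }\partial B_{r_j},\qquad r_1\le C\log M,\qquad
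 \Hm(\Sigma)\ge cM(\log M)^{-n(1-s)/s}.
\]
\end{theorem}

\begin{theorem}\label{corr}
For every $\beta\in(0,1)$ there are admissible sets whose boundaries $\Sigma_k$
converge in $C^1$ to the unit sphere and satisfy $\int_{\Sigma_k}|H_s|^\beta\to0$.
\end{theorem}

\begin{theorem}\label{pos}
If $s>m/n$, every admissible set satisfies
$\Hm(\Sigma)^{1-s/m}\le C\int_\Sigma|H_s|\,d\Hm$.
\end{theorem}

We remark that two cases are not decided here. One is \eqref{A} at the single
order $s=m/n$, for $q\ge s$. The other is \eqref{MS} for nonconstant functions
in the range $m/n\le s\le q$.

\subsection{Plan of the paper}
Section \ref{prelim} collects the results that we quote. In Sections
\ref{radial} and \ref{waves} we prove Theorems \ref{shells} and \ref{corr}.
In Section \ref{tech} we introduce the stress tensor of a general hypersurface
and estimate the area of the points around which the curvature is small. In
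Section \ref{last} we prove Theorem \ref{pos} and conclude the proof of Theorem
\ref{main}.

\section{Setting and preliminary results}\label{prelim}

Set $L(A,B):=\int_A\int_B|x-y|^{-n-s}\,dx\,dy$ and $P_s(E):=L(E,E^c)$. The
functional $P_s$ is subadditive. If $A$ is contained in one of the phases $E$,
$E^c$ and $D$ is the other one, then
\begin{equation}\label{toggle}
 P_s(E\triangle A)-P_s(E)=P_s(A)-2L(A,D),\qquad L(A,D)\le C|A|\dist(A,D)^{-s}.
\end{equation}
By \cite[Lemma 3.1]{GNT}, for $0\le a<b$ we have
\begin{equation}\label{annulus}
 P_s(B_b\setminus B_a)\le Cb^m(b-a)^{1-s}\le C|B_b\setminus B_a|^{1-s}b^{ms}.
\end{equation}
By the same lemma, $P_s(B_{a+\delta}\setminus B_a)\ge c\delta^{1-s}$ for small
$\delta$, uniformly for $a$ in compact subsets of $(0,\infty)$. If $E$ is
admissible and $\phi_t$ is the flow of $X\in C_c^\infty(\R^n;\R^n)$, then
\cite[Theorem 6.1]{F2M3} gives
\begin{equation}\label{var}
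 \frac d{dt}\Big|_{t=0}P_s(\phi_t(E))=\int_\Sigma H_s\,X\cdot\nu\,d\Hm .
\end{equation}

We write $Y=(x,z)\in\R^n\times(0,\infty)$, identify $\R^n$ with $\{z=0\}$, and
denote by $\B_r(y)$ the upper half-ball centered at $y\in\R^n$. The extension
\cite{CS} of $u:\R^n\to[0,1]$ is its convolution $U$ with the probability kernel
$cz^s|Y|^{-n-s}$. It is analytic in $\{z>0\}$, and
\begin{equation}\label{grad}
 e:=z^{1-s}|\nabla U|^2\le Cz^{-1-s}.
\end{equation}
If $u=\one_E$ with $E$ admissible, then $U$ minimizes $\int z^{1-s}|\nabla V|^2$
among functions $V$ with trace $u$, and $\int e=c_*P_s(E)$ with $c_*=c_*(n,s)$.

Finally, we recall Serre's compensated integrability and the rectifiable
Reifenberg theorem of Naber and Valtorta.

\begin{theorem}[\cite{Ser}]\label{serre}
If $A$ is a smooth, compactly supported field of positive semidefinite symmetric
matrices on $\R^n$, then $\int(\det A)^{1/m}\le C_n\|\dv A\|_{L^1}^{n/m}$.
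\end{theorem}

For a measure $\mu$ set
$\beta_\mu(y,t)^2:=t^{-m-2}\inf_\Pi\int_{B_t(y)}\dist(w,\Pi)^2\,d\mu(w)$,
where $\Pi$ ranges over affine hyperplanes.

\begin{theorem}[{\cite[Theorem 3.3]{NV}}]\label{reif}
There are $\delta_R,C_R>0$, depending only on $n$, with the following property.
Let $\mu$ be the restriction of $\Hm$ to a Borel set of finite measure. If
\[
 \int_{B_R(x)}\int_0^{2R}\beta_\mu(y,t)^2\,\frac{dt}t\,d\mu(y)\le\delta_RR^m
 \qquad\text{for all }x\in\R^n,\ 0<R\le r,
\]
then $\mu(B_R(x))\le C_RR^m$ for all $x\in\R^n$ and $0<R\le r$.
\end{theorem}

\section{Existence of penalized radial maximizers}\label{radial}

In this section we prove Theorem \ref{shells}. Given
$r_1\ge\dots\ge r_M\ge r_{M+1}=0$, set
\[
 A_j:=B_{r_j}\setminus B_{r_{j+1}},\qquad
 E(\mathbf r):=\bigcup_{j\text{ odd}}A_j,\qquad
 w_j:=j^s-(j-1)^s\le j^{s-1},
\]
and consider the functional
\[
 \mathcal F(\mathbf r):=P_s(E(\mathbf r))-\sum_{j=1}^Mj^s|A_j|
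 =P_s(E(\mathbf r))-\sum_{j=1}^Mw_j|B_{r_j}|.
\]
The first lemma adapts \cite[Theorem 3.4]{GNT}. Concentric spheres with a
different prescribed curvature appear in the self-shrinkers of \cite{CN}.

\begin{lemma}\label{max}
The functional $\mathcal F$ has a maximizer. Every maximizer satisfies
$r_1>\dots>r_M>0$ and $|H_s|=w_j$ on $\partial B_{r_j}$.
\end{lemma}

\begin{proof}
We have $\one_{E(\mathbf r)}=\sum_j(-1)^{j+1}\one_{B_{r_j}}$. The triangle
inequality for the $W^{s,1}$ seminorm and \eqref{annulus} show that $\mathcal F$ is
continuous and that $\mathcal F\le CMr_1^{n-s}-|B_{r_1}|$. Hence a maximizer exists.

In the next two comparisons the constants may depend on the maximizer. Suppose
that $r_M=0$, and move the first vanishing radius to $\delta$. This changes the
phase of $B_\delta$. By \eqref{toggle}, $\mathcal F$ increases by at least
$c\delta^{n-s}-C\delta^n$, which is positive for small $\delta$.

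Suppose next that $r_j=r_{j+1}=a>0$, where $j$ is the first index with $r_j=a$.
Move $r_j$ to $a+(K+1)\delta$ and $r_{j+1}$ to $a+K\delta$. For small $\delta$ this
changes the phase of a shell of width $\delta$, whose distance from the other
phase is at least $K\delta$. So $\mathcal F$ increases by at least
$(c-CK^{-s})\delta^{1-s}-CK\delta$. This is positive if we take first $K$ large
and then $\delta$ small.

Thus the radii are positive and distinct, and $\partial_{r_j}\mathcal F=0$ for
every $j$. By \eqref{var}, this means $(-1)^{j+1}H_s=w_j$ on $\partial B_{r_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shells}]
Let $E=E(\mathbf r)$ be a maximizer. The curvature bound is given by Lemma
\ref{max}.

To estimate $r_1$, fix $2\le j\le M+1$ and replace $r_1,\dots,r_{j-1}$ with $r_j$.
The new set is $E\cap B_{r_j}$. Maximality, subadditivity, \eqref{annulus} and
Young's inequality give
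\[
 \sum_{i<j}i^s|A_i|\le\sum_{i<j}P_s(A_i)\le C\sum_{i<j}|A_i|^{1-s}r_1^{ms}
 \le\frac12\sum_{i<j}i^s|A_i|+Cr_1^m\sum_{i<j}i^{s-1}.
\]
The last sum is at most $Cj^s$, so $\sum_{j/2\le i<j}|A_i|\le Cr_1^m$. At most
$C\log M$ such blocks cover all the indices. Therefore
$|B_{r_1}|\le Cr_1^m\log M$, that is, $r_1\le C\log M$.

To estimate the area, we test $\mathcal F$ with equally spaced radii, with outer
radius $a$ and gap $g=a/M$. This set has volume at least $|B_a|/2$, and each of its
points is within distance $2g$ of a ball of radius $g/2$ contained in the
complement. So $\mathcal F\ge ca^ng^{-s}-M^s|B_a|$, and the choice of a small
$a=a(n,s)$ gives $\max\mathcal F\ge cM^s$. By \eqref{annulus} and H\"older's
inequality,
\[
 cM^s\le P_s(E)\le C\sum_j|A_j|^{1-s}r_j^{ms}\le Cr_1^{n(1-s)}\,\Hm(\Sigma)^s .
\]
Together with the bound on $r_1$, this concludes the proof.
\end{proof}

\section{Corrugated spheres}\label{waves}

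Here we concentrate the curvature of the sphere on thin stripes, by a corrugation
in the spirit of Nash \cite{Nash}. Let $\kappa>0$ be the curvature of $B_1$. For a
trigonometric polynomial $\phi$ set
\[
 \mathcal L\phi(t):=\frac2s\int_{\R^m}
 \frac{\phi(t+\xi_1)-\phi(t)-\xi_1\phi'(t+\xi_1)}{|\xi|^{n+s}}\,d\xi .
\]
We have $\int_{\R^m}(1-\cos j\xi_1)|\xi|^{-n-s}d\xi=c_1|j|^{1+s}$ for all real $j$,
with $c_1>0$. This identity and its derivative in $j$ give
$\mathcal Le^{ijt}=2c_1|j|^{1+s}e^{ijt}$. Hence every trigonometric polynomial
with zero mean is in the range of $\mathcal L$. For $\omega\in\Sp$, let
$b(\omega):=e_1-\omega_1\omega$ be the gradient of $\omega_1$.

\begin{lemma}\label{wkb}
Let $a\in C^\infty(\Sp)$ and $h(\omega):=k^{-1-s}a(\omega)\phi(k\omega_1)$. As
$k\to\infty$, the radial graph of $R:=1+h$ satisfies, uniformly in $\omega$,
\[
 H_s(R(\omega)\omega)=\kappa+a(\omega)|b(\omega)|^{1+s}\,(\mathcal L\phi)(k\omega_1)+o(1).
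\]
\end{lemma}

\begin{proof}
Here constants depend also on $a$ and $\phi$. We have $\|h\|_{C^1}\le Ck^{-s}$ and
$\|h\|_{C^2}\le Ck^{1-s}$. For $\theta\in\Sp$ let $d:=|\theta-\omega|$ and
\[
 Q:=h(\theta)-h(\omega)-(\theta-\omega)\cdot\nabla h(\theta),
 \qquad\text{so that}\qquad |Q|\le C\min\{k^{1-s}d^2,k^{-s}d\}.
\]
In particular $\int_{\Sp}|Q|d^{-n-s}d\theta\le C$. Set $x=R(\omega)\omega$ and
$y=R(\theta)\theta$. Then $\nu\,d\Hm=R^{m-1}(R\theta-\nabla h)\,d\theta$, and
\begin{align*}
 (y-x)\cdot(R(\theta)\theta-\nabla h(\theta))
 &=\tfrac12R(\theta)R(\omega)d^2+(h(\theta)-h(\omega))^2+R(\omega)Q,\\
 |x-y|^2&=R(\theta)R(\omega)d^2+(h(\theta)-h(\omega))^2=d^2(1+O(k^{-s})).
\end{align*}
Thus \eqref{H} gives $H_s(x)=\kappa+\frac2s\int_{\Sp}Q\,d^{-n-s}d\theta+O(k^{-s})$.

Now substitute $\theta=\exp_\omega(\xi/k)$ and let $t=k\omega_1$, $b=b(\omega)$. We
have $k^{1+s}|Q|\le C\min\{|\xi|^2,|\xi|\}$. Moreover, for bounded $\xi$ and
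uniformly in $\omega$,
\[
 k^{1+s}Q=a(\omega)\big[\phi(t+b\cdot\xi)-\phi(t)-(b\cdot\xi)\phi'(t+b\cdot\xi)\big]+o(1).
\]
The claim follows by dominated convergence, after a rotation and a dilation in $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
Fix $\eps>0$. Since $\beta<1$, there is a Fej\'er kernel $g$ with mean one and
$\int_0^{2\pi}g^\beta\le\eps$. Choose $\phi$ with $\mathcal L\phi=\kappa(g-1)$. Let
$\chi:\Sp\to[0,1]$ be smooth, zero near $\pm e_1$, and equal to one outside a set
of measure $\eps$. Lemma \ref{wkb} with $a=\chi|b|^{-1-s}$ gives
\[
 H_s=\kappa\big(1-\chi+\chi\,g(k\omega_1)\big)+o(1).
\]
The graphs converge to $\Sp$ in $C^1$, and $g(k\omega_1)^\beta$ converges weakly to
the mean of $g^\beta$. Hence $\limsup_k\int|H_s|^\beta\le C\eps$, and a diagonal
argument concludes the proof.
\end{proof}

\section{Properties of general hypersurfaces}\label{tech}

In this section $E$ is admissible, $s\in(0,1)$ is arbitrary, and $U$ is the
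extension of $\one_E$. Let $\lambda$ be the measure $c_*|H_s|\,d\Hm$ on $\Sigma$.
For $y\in\R^n$ we define the scale invariant quantities
\begin{gather*}
 \Theta(y,r):=r^{s-n}\int_{\B_r(y)}e,\qquad
 \ell(y,r):=r^{s-m}\lambda(B_r(y)),\qquad
 J(y,r):=\int_0^r\ell(y,t)\frac{dt}t,\\
 W(y;r,R):=2\int_{\B_R(y)\setminus\B_r(y)}z^{1-s}
 \frac{|(Y-y)\cdot\nabla U|^2}{|Y-y|^{n+2-s}}\,dY,
\end{gather*}
as well as $\Theta^*:=\Theta+2J$ and $\G:=1+\Theta+\ell$. Note that $J$ is finite,
because $\Sigma$ is smooth.

The extension of the half-space $\{x_n<0\}$ depends only on the polar angle in the
plane $(x_n,z)$, and its gradient has modulus $cz^{s-1}(x_n^2+z^2)^{-s/2}$. We denote
by $\Theta_0\in(0,\infty)$ the corresponding constant value of $\Theta(0,r)$.

\subsection{Monotonicity and the stress tensor}
Let $\mathbf X=(X,Z)$ be smooth and compactly supported in $\{z\ge0\}$, with $Z=0$
on $\{z=0\}$. Let $\Phi_t$ be its flow and $\phi_t$ the induced flow on $\R^n$. The
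energy of $U\circ\Phi_t^{-1}$ is at least $c_*P_s(\phi_t(E))$, with equality at
$t=0$. Both quantities are differentiable at $t=0$, so \eqref{var} gives
\begin{equation}\label{FV}
 \int z^{1-s}\Big[|\nabla U|^2\Big(\dv\mathbf X+(1-s)\frac Zz\Big)
 -2\nabla U\cdot D\mathbf X\,\nabla U\Big]dY=c_*\int_\Sigma H_s\,X\cdot\nu\,d\Hm .
\end{equation}
The next lemma is the monotonicity formula of \cite{CRS,MSW} with a curvature term.

\begin{lemma}\label{mono}
For $0<r<R$ we have
\begin{equation}\label{m1}
 |\Theta(y,R)-\Theta(y,r)-W(y;r,R)|\le J(y,R)-J(y,r).
\end{equation}
In particular,
\begin{equation}\label{m2}
 \Theta^*(y,R)-\Theta^*(y,r)\ge W(y;r,R)+J(y,R)-J(y,r)\ge0 .
\end{equation}
If $y\in\Sigma$, then $\liminf_{r\to0}\Theta(y,r)\ge\Theta_0$.
\end{lemma}

\begin{proof}
Let $y=0$, and use \eqref{FV} with smooth radial approximations of
$Y\one_{\{|Y|<r\}}$. For almost every $r$ we obtain
\[
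 \partial_r\Theta(0,r)=\partial_rW(0;r_0,r)
 -c_*r^{s-n-1}\int_{\Sigma\cap B_r}H_s\,x\cdot\nu\,d\Hm ,
\]
where $r_0<r$ is arbitrary. The last term has modulus at most $\ell(0,r)/r$, and
\eqref{m1} follows. The final claim is Fatou's lemma, since the blow-ups of $E$ at
$y\in\Sigma$ converge to a half-space.
\end{proof}

We now define the energy density $\rho$ and the stress tensor $T$ on $\R^n$ by
\[
 \rho:=\int_0^\infty e\,dz,\qquad
 F:=\frac2s\int_0^\infty z^{1-s}\,\nabla_xU\otimes\nabla_xU\,dz,\qquad
 T:=\rho I-sF .
\]
For the half-space, $T$ is diagonal and depends only on $x_n$. Moreover, in polar
coordinates,
\[
 T_{nn}=c|x_n|^{-s}\int_0^{\pi/2}(\sin\vartheta\cos\vartheta)^{s-1}\cos2\vartheta\,d\vartheta=0 .
\]
Hence the stress tensor of a half-space is divergence free.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on
$[2,\infty)$.

\begin{lemma}\label{stress}
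We have $|\dv T|\le\lambda$ as measures. For $\varphi\in C_c^\infty(\R^n)$ and $h>0$,
\begin{align}
 \Big|\int\varphi\,\chi(z/h)\,z^{1-s}\big(2|\nabla_xU|^2-s|\nabla U|^2\big)dY\Big|
 &\le C\int_{\{h<z<2h\}}|\varphi|\,e+Ch^{1-s}\|\nabla\varphi\|_{L^1},\label{eq1}\\
 \Big|\int\varphi\,(\tr F-\rho)\,dx\Big|
 &\le Ch^{-s}\|\varphi\|_{L^1}+Ch^{1-s}\|\nabla\varphi\|_{L^1}.\label{eq2}
\end{align}
\end{lemma}

\begin{proof}
Take $\mathbf X=(\chi(z/h)X(x),0)$ in \eqref{FV} and let $h\to\infty$. By
\eqref{grad} we get $\int T:DX=c_*\int_\Sigma H_sX\cdot\nu$, which is the first claim.

Next take $\mathbf X=(0,z\chi(z/h)\varphi(x))$, so that the right-hand side of
\eqref{FV} vanishes. The terms with no derivative on $\chi$ or $\varphi$ give the
integral on the left of \eqref{eq1}. The terms with $\chi'$ are bounded by
$C\int_{\{h<z<2h\}}|\varphi|e$. The term with $\nabla\varphi$ is bounded by
\[
 C\int_{\{z<2h\}}z\,e\,|\nabla\varphi|\le C\|\nabla\varphi\|_{L^1}\int_0^{2h}z^{-s}dz,
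\]
which is finite since $s<1$. This proves \eqref{eq1}. To get \eqref{eq2}, we
estimate all contributions of $\{z>h\}$ by \eqref{grad}.
\end{proof}

So $T$ is positive definite after averaging, up to a corrector that does not depend
on $E$. This allows us to apply Theorem \ref{serre}. Set $n':=n/m$.

\begin{proposition}\label{high}
For $0<\tau\le1$ we have
$\int_{B_2}\G(y,\tau)^{n'}dy\le C\big(1+\tau^s\G(0,8)\big)^{n'}$.
\end{proposition}

\begin{proof}
Let a subscript $\tau$ denote convolution with a standard mollifier that is
supported in $B_{2\tau}$ and is at least $c\tau^{-n}$ on $B_\tau$. By \eqref{eq2}
with $h=\tau$, we have $0\le F_\tau\le(\rho_\tau+C_1\tau^{-s})I$. Therefore
\[
 A:=T_\tau+C_1\tau^{-s}I\ge(1-s)\rho_\tau I,\qquad |A|\le C(\rho_\tau+\tau^{-s}).
\]
Apply Theorem \ref{serre} to $\zeta A$, where $\zeta\in C_c^\infty(B_3)$ is
nonnegative and equal to one on $B_2$. Using Lemma \ref{stress} and \eqref{grad},
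we get
\[
 \|\rho_\tau\|_{L^{n'}(B_2)}\le C\Big(\lambda(B_5)+\int_{B_5}\rho+\tau^{-s}\Big)
 \le C\big(\G(0,8)+\tau^{-s}\big).
\]
Since $\Theta(y,\tau)\le C\tau^s\rho_\tau(y)$, this bounds the contribution of
$\Theta$. For $\ell$, Fubini's theorem and the identity $mn'=n$ give
\[
 \int_{B_2}\ell(y,\tau)^{n'}dy
 \le\tau^{(s-m)n'}\lambda(B_3)^{n'-1}\int_{B_2}\lambda(B_\tau(y))\,dy
 \le C\tau^{sn'}\lambda(B_3)^{n'}.\qedhere
\]
\end{proof}

\subsection{Compactness and splitting}
For a sequence of admissible sets $E_k$, we add the index $k$ to all the
quantities above.

\begin{lemma}\label{limit}
Suppose that $\sup_k\Theta_k(0,R)<\infty$. Along a subsequence, $U_k$ converges in
$C^1_{\rm loc}(\{z>0\})$ to the extension $U$ of a function $u$ that takes only the
values $0$ and $1$ in $B_R$. Moreover, if $\rho$ and $F$ are defined from $U$, then
\[
 \rho_k\rightharpoonup\rho+\mathfrak m,\qquad F_k\rightharpoonup F+\mathfrak M
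 \qquad\text{as measures in }B_R,
\]
where $\mathfrak M$ is positive semidefinite and $\tr\mathfrak M=\mathfrak m$.
\end{lemma}

\begin{proof}
Let $u$ be a weak-$*$ limit of $\one_{E_k}$. The convergence of $U_k$ follows from
the convolution formula. By \eqref{grad}, $\rho_k$ is bounded in
$L^1_{\rm loc}(B_R)$. The Cauchy--Schwarz inequality gives
$|U_k(x,z)-\one_{E_k}(x)|^2\le Cz^s\rho_k(x)$, so $\one_{E_k}\to u$ in
$L^2_{\rm loc}(B_R)$.

For each $h>0$, the contributions of $\{z>h\}$ to $\rho_k$ and $F_k$ converge by
\eqref{grad} and dominated convergence. So $\mathfrak m$ and $\mathfrak M$ are the
limits of the contributions of $\{z<h\}$, as $k\to\infty$ and then $h\to0$. In
particular $\mathfrak M\ge0$. Now take the same two limits in \eqref{eq1}. The
right-hand side tends to zero, because the energy of $U$ is locally finite over
$B_R$ by Fatou's lemma. This gives $\tr\mathfrak M=\mathfrak m$.
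\end{proof}

\begin{lemma}\label{nondeg}
If $\Theta(y,t)\le2\Theta_0$ and $\Theta(y,t/2)\ge\Theta_0/2$, then
$\int_{\B_t(y)}z^{1-s}|\nabla_xU|^2\ge ct^{n-s}$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence, with $y=0$ and $t=1$, along which the integral tends
to zero. In Lemma \ref{limit} we then have $\mathfrak M=0$, and hence
$\mathfrak m=0$. Also $\nabla_xU=0$ in $\B_1$, and so everywhere by analyticity.
Thus $u$ and $U$ are constant. It follows that $\rho_k\rightharpoonup0$ in $B_1$,
against $\Theta_k(0,1/2)\ge\Theta_0/2$.
\end{proof}

The following is a cone splitting lemma in the sense of \cite{ChN}.

\begin{lemma}\label{split}
Given $\theta,\tau,\eps>0$, there is $\eta=\eta(n,s,\theta,\tau,\eps)>0$ with the
following property. Let $y_0,\dots,y_m\in B_r(x)$ be such that each $y_i$, $i\ge1$,
has distance at least $\tau r$ from the affine span of the previous points. If
\[
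 \Theta(y_0,8r)\le\theta\qquad\text{and}\qquad
 \Theta^*(y_i,8r)-\Theta^*(y_i,r)\le\eta\quad\text{for all }i,
\]
then $\Theta(y_0,4r)\le\Theta_0+\eps$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$, $r=1$ and $y_0=0$, and apply
Lemma \ref{limit} with $R=8$. We may assume that $y_1,\dots,y_m$ converge to a basis
of $\{x_n=0\}$. By \eqref{m1} and \eqref{m2}, we have $W_k(y_i;1,8)\to0$ and
$\lambda_k(B_7)\to0$. Along a further subsequence, $\Theta_k(0,\cdot)$ converges on
$[1,8]$ to a constant $\bar\Theta\ge\Theta_0+\eps$.

The region $\mathcal A:=\B_6\setminus\B_3$ lies in $\B_8(y_i)\setminus\B_1(y_i)$ for
every $i$. Hence $z^{1-s}|(Y-y_i)\cdot\nabla U_k|^2\to0$ in $L^1(\mathcal A)$.
Taking differences,
\begin{equation}\label{tang}
 \int_{\mathcal A}z^{1-s}|\partial_{x_j}U_k|^2\to0\qquad\text{for }j<n .
\end{equation}
By analyticity, $U$ is $0$-homogeneous and independent of $x_1,\dots,x_m$. So $u$ is
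constant or the indicator function of a half-space. In both cases its stress tensor
is divergence free, and its density $\Theta_U$ is at most $\Theta_0$.

In the annulus $\{3<|x|<6\}$, \eqref{tang} and Lemma \ref{limit} give
$\mathfrak M=e_n\otimes e_n\,\mathfrak m$. Passing to the limit in
$|\dv T_k|\le\lambda_k$, we find $\dv\big((I-s\,e_n\otimes e_n)\mathfrak m\big)=0$
there. Since $s\ne1$ and the annulus is connected, $\mathfrak m=a\,dx$ for a constant
$a$. The limit of the energy in $\B_{R}\setminus\B_{R'}$, for $3<R'<R<6$, can now be
computed in two ways:
\[
 \bar\Theta\,(R^{n-s}-R'^{\,n-s})=\Theta_U(R^{n-s}-R'^{\,n-s})+a|B_1|(R^n-R'^{\,n}).
\]
This forces $a=0$ and $\bar\Theta=\Theta_U\le\Theta_0$, a contradiction.
\end{proof}

\subsection{Area of the points with small curvature}
We follow the method of Naber and Valtorta \cite{NV}, which was applied to sets with
zero curvature in \cite{WWW}. Let $\eps_0\in(0,\Theta_0)$ be a small constant, fixed
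in the next lemma. Set
\begin{gather*}
 G_\theta(r):=\{y\in\Sigma:\ J(y,8r)\le\eps_0/8,\ \ \Theta^*(y,8r)\le\theta\},\\
 D(\theta):=\sup_{x\in\R^n,\ r>0}r^{-m}\,\Hm\big(G_\theta(r)\cap B_r(x)\big).
\end{gather*}
The sets $G_\theta(r)$ grow as $r$ decreases, by \eqref{m2}. Also $D(\theta)$ is
finite, since $\Sigma$ is smooth and compact. Our aim is a bound independent of $E$.

\begin{lemma}\label{flat}
If $\eps_0=\eps_0(n,s)$ is small enough, then $D(\Theta_0+\eps_0)\le C$.
\end{lemma}

\begin{proof}
Fix $r$, and let $\mu$ be the restriction of $\Hm$ to $G:=G_{\Theta_0+\eps_0}(r)$. By
Lemma \ref{mono}, every $y\in G$ satisfies $W(y;0,8r)\le\eps_0$ and
$\Theta_0/2\le\Theta(y,t)\le2\Theta_0$ for $t\le8r$. Set
\[
 V(w,t):=t^{s-n-2}\int_{\B_t(w)}z^{1-s}|(Y-w)\cdot\nabla U|^2dY .
\]
Fubini's theorem gives $\int_0^{8r}V(w,t)\frac{dt}t\le C\eps_0$ for $w\in G$.

Let $y\in G$ and $t\le2r$. Unless it is trivially zero, $t^{m+2}\beta_\mu(y,t)^2$ is
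the least eigenvalue of $\int_{B_t(y)}(w-\bar w)\otimes(w-\bar w)\,d\mu(w)$, where
$\bar w$ is the barycenter of $\mu$ in $B_t(y)$. A variance is at most a second
moment, so for every $Y$ we have
\[
 t^{m+2}\beta_\mu(y,t)^2\,|\nabla_xU(Y)|^2\le\int_{B_t(y)}|(Y-w)\cdot\nabla U(Y)|^2\,d\mu(w).
\]
We multiply by $z^{1-s}$, integrate over $\B_t(y)$ and use Lemma \ref{nondeg}. This gives
\[
 \beta_\mu(y,t)^2\le Ct^{-m}\int_{B_t(y)}V(w,2t)\,d\mu(w).
\]
Let $d(R):=\sup\{t^{-m}\mu(B_t(x)):x\in\R^n,\ t\le R\}$. By Fubini's theorem, for $R\le r$,
\begin{equation}\label{dini}
 \int_{B_R(x)}\int_0^{2R}\beta_\mu(y,t)^2\frac{dt}t\,d\mu(y)\le C\eps_0\,d(3R)^2R^m .
\end{equation}
We may assume that $C_R$ is at least twice the volume of the unit ball of $\R^m$. Then
$d(R)\le C_R$ for small $R$, because $\Sigma$ is smooth. Suppose that $d(R/2)\le C_R$
for some $R\le r$. A covering argument gives $d(3R)\le C_nC_R$. If $\eps_0$ is small,
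\eqref{dini} and Theorem \ref{reif} then give $d(R)\le C_R$. By induction,
$d(r)\le C_R$.
\end{proof}

\begin{proposition}\label{good}
For every $\theta_1>0$ we have $D(\theta_1)\le C(n,s,\theta_1)$.
\end{proposition}

\begin{proof}
Let $\tau\in(0,1)$ be chosen below. Let $\eta\le\eps_0/4$ be given by Lemma
\ref{split} for $\theta_1$, $\tau$ and $\eps_0/4$. Fix
$\theta\in(\Theta_0+\eps_0,\theta_1]$ and a ball $B_r(x)$, and set
\[
 S:=\{y\in G_\theta(r)\cap B_r(x):\ \Theta^*(y,r)>\theta-\eta\}.
\]
We claim that $S$ lies within distance $\tau r$ of an affine space of dimension $m-1$.
If not, $S$ contains points $y_0,\dots,y_m$ as in Lemma \ref{split}, and so
\[
 \theta-\eta<\Theta^*(y_0,4r)\le\Theta_0+\frac{\eps_0}4+\frac{\eps_0}4 .
\]
This is impossible, and the claim follows.

Thus $S\subset G_\theta(\tau r)$ is covered by $C\tau^{1-m}$ balls of radius $\tau r$.
The other points of $G_\theta(r)\cap B_r(x)$ belong to $G_{\theta-\eta}(r/8)$. Therefore
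\[
 D(\theta)\le C\tau D(\theta)+CD(\theta-\eta),\qquad C=C(n).
\]
We fix $\tau$ with $C\tau\le1/2$ and absorb the first term. After at most
$\theta_1/\eta$ iterations, Lemma \ref{flat} applies.
\end{proof}

\section{Area bound and proof of the main result}\label{last}

We now assume that $s>m/n$, that is, $sn'>1$. Fix $\gamma>0$ with $s-\gamma>m/n$. An
equivalent form of this condition is
\begin{equation}\label{gamma}
 \frac{s-\gamma}{m-s+\gamma}>\frac1m=n'-1 .
\end{equation}
We first prove a local estimate.

\begin{proposition}\label{local}
For every admissible set and every ball,
$\Hm(\Sigma\cap B_r(x))\le Cr^m\,\G(x,8r)^{n'}$.
\end{proposition}

\begin{proof}
Let $K$ be the least constant for which the estimate holds on all balls, for the given
set $E$. It is finite, since $\G\ge1$ and $\Sigma$ is smooth and compact. By scaling we
only need to consider the ball $B_1$. Write $\G_0:=\G(0,8)$.

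Suppose first that $\G_0\ge\tau^{-s}$, where $\tau\in(0,1)$. By Fubini's theorem and
Proposition \ref{high},
\[
 \Hm(\Sigma\cap B_1)\le C\tau^{-n}\int_{B_2}\Hm(\Sigma\cap B_{\tau/8}(y))\,dy
 \le\frac{CK}\tau\int_{B_2}\G(y,\tau)^{n'}dy\le CK\tau^{sn'-1}\G_0^{n'} .
\]
Since $sn'>1$, we can fix $\tau=\tau(n,s)$ so that the last term is at most
$\frac K2\G_0^{n'}$.

Suppose now that $\G_0<\tau^{-s}$. Then $\lambda(B_8)\le C$, and $\Theta(y,7)\le C$ for
$y\in B_1$. Given $\Lambda\ge1$, call $y\in\Sigma\cap B_1$ \emph{good} if
$\ell(y,t)\le\Lambda t^\gamma$ for all $t\le7$, and \emph{bad} otherwise. For a bad point,
let $t_y$ be the supremum of the radii $t\le7$ at which this inequality fails. Then
\begin{equation}\label{stop}
 \lambda(B_{t_y}(y))\ge\Lambda t_y^{m-s+\gamma},\qquad\text{and so}\qquad
 t_y\le C\Lambda^{-1/(m-s+\gamma)} .
\end{equation}
For large $\Lambda$ we have $40t_y\le7$. Since $\ell(y,t)\le\Lambda t^\gamma$ on
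$(t_y,7]$, \eqref{m1} gives $\G(y,40t_y)\le C\Lambda$.

By Vitali's lemma, there are disjoint balls $B_{t_i}(y_i)$, with $t_i=t_{y_i}$, such
that the balls $B_{5t_i}(y_i)$ cover the bad points. By the definition of $K$ and
\eqref{stop}, the bad points have measure at most
\[
 CK\Lambda^{n'}\sum_it_i^m
 \le CK\Lambda^{n'-1}\sum_it_i^{s-\gamma}\lambda(B_{t_i}(y_i))
 \le CK\Lambda^{\,n'-1-\frac{s-\gamma}{m-s+\gamma}} .
\]
By \eqref{gamma}, we can fix $\Lambda=\Lambda(n,s)$ so that this is at most $K/2$.

At a good point we have $J(y,t)\le\Lambda t^\gamma/\gamma$ and, by \eqref{m1},
$\Theta^*(y,t)\le C\Lambda$ for all $t\le7$. So the good points belong to
$G_\theta(r_0)$, with $\theta$ and $r_0$ depending only on $n$ and $s$. By Proposition
\ref{good}, their measure is at most $C$.

In both cases $\Hm(\Sigma\cap B_1)\le(C+K/2)\,\G_0^{n'}$. Hence $K\le C+K/2$, and the
proof is complete.
\end{proof}

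\begin{proof}[Proof of Theorem \ref{pos}]
Since $U$ has finite energy, $\Theta(y,R)\to0$ as $R\to\infty$. So Lemma \ref{mono}
gives, for $y\in\Sigma$ and $r>0$,
\begin{equation}\label{pot}
 \Theta(y,r)\le\int_r^\infty\ell(y,t)\frac{dt}t,\qquad
 \Theta_0\le\int_0^\infty\ell(y,t)\frac{dt}t .
\end{equation}
In particular $\lambda\ne0$. After a dilation we may assume that $\lambda(\R^n)=1$, and
we have to show that $\Hm(\Sigma)\le C$.

Now $\ell(y,t)\le t^{s-m}$. Choose $R_0$ and $c_0$, depending only on $n$ and $s$, with
\[
 \int_{R_0}^\infty t^{s-m}\frac{dt}t+\int_0^{R_0}c_0t^\gamma\frac{dt}t<\Theta_0 .
\]
By \eqref{pot}, for each $y\in\Sigma$ there is $t\le R_0$ with $\ell(y,t)>c_0t^\gamma$.
Let $t_y$ be the supremum of such radii. Then
$\lambda(B_{t_y}(y))\ge c_0t_y^{m-s+\gamma}$, and \eqref{pot} gives $\G(y,40t_y)\le C$.
Take disjoint balls $B_{t_i}(y_i)$, with $t_i=t_{y_i}$, such that the balls
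$B_{5t_i}(y_i)$ cover $\Sigma$. By Proposition \ref{local},
\[
 \Hm(\Sigma)\le C\sum_it_i^m\le C\sum_it_i^{s-\gamma}\lambda(B_{t_i}(y_i))\le C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s<m/n$. For the sets of Theorem \ref{shells},
\[
 \int_\Sigma|H_s|^{q/s}\le Cr_1^m\sum_{j=1}^Mj^{-q(1-s)/s}
 \le C_q(\log M)^{m+1}\max\big\{1,M^{1-q(1-s)/s}\big\}.
\]
On the other hand, $\Hm(\Sigma)^{1-q/m}$ is at least $M^{1-q/m}$, up to a constant and a
power of $\log M$. Since $q<m$ and $(1-s)/s>1/m$, inequality \eqref{A} fails as
$M\to\infty$. If $q<s$, it fails by Theorem \ref{corr} with $\beta=q/s$, because
$\Hm(\Sigma_k)\to\Hm(\Sp)$. As \eqref{A} is the case $v\equiv1$ of \eqref{MS}, this
proves (i).

If $m/n<s\le q$, Theorem \ref{pos} and H\"older's inequality give
\[
 \Hm(\Sigma)^{1-s/m}\le C\Big(\int_\Sigma|H_s|^{q/s}\Big)^{s/q}\Hm(\Sigma)^{1-s/q},
\]
which is (ii).
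\end{proof}

\end{document}
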